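\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\bP}{\mathbf P}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
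\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\trace}{trace}

\title{Derivation of the Euler--Maxwell equations from von Neumann's equation with quantized radiation field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the 3D relativistic Euler--Maxwell equations of a cold plasma from the von Neumann equation for $N$ charges coupled to the quantized electromagnetic field. The mean field limit, the semi-classical limit and the removal of the ultraviolet cutoff are performed together. The radius $r$ of the charges may be as small as $1/N$, which is the classical electron radius, and the only other restriction is $\hbar/r\to0$. When $r$ is of order $1/N$, the field which each charge exerts on itself survives in the limit and renormalizes the mass of the fluid. The convergence is quantitative and holds as long as the limiting solution is smooth. The same result holds for classical charges. The proof is a Gronwall estimate for a modulated energy, which is defined after dressing every charge with its own retarded field.
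\end{abstract}

\section{Introduction}

\textbf{General background.} The motion of $N$ classical charges in the electromagnetic field that they generate is described by the Abraham model \cite{Spohn}. In mean field units it reads
\begin{equation}\label{abraham}
\left\{\begin{aligned}
&\dot x_j=v_j,\qquad \tfrac{d}{dt}\big(\gamma(v_j)v_j\big)=(\varphi_r\star E)(x_j)+v_j\times(\varphi_r\star B)(x_j),\\
&(E,B)\text{ solves Maxwell's equations with charge and current }\tfrac1N\textstyle\sum_j(1,v_j)\varphi_r(\cdot-x_j).
\end{aligned}\right.
\end{equation}
Here $\gamma(v)=(1-|v|^2)^{-1/2}$ and $\varphi_r=r^{-3}\varphi(\cdot/r)$, where $\varphi\ge0$ is a fixed radial Schwartz function of integral $1$. We work on $\T^3=\R^3/\mathbb Z^3$. The fields have mean zero, and a uniform background cancels the mean charge and the mean current.

The unit of length is the skin depth $Ne^2/(mc^2)$. Thus, if the particles stay the same and only their number grows, the radius $r$ is proportional to $1/N$. The energy of the field attached to one charge, divided by its rest energy, is of order
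\[
\kappa_N:=\frac1{Nr}.
\]

The mean field limit of \eqref{abraham} should be the Vlasov--Maxwell system. For fixed $r$, Golse \cite{Golse} obtained a regularized version of this system; see also \cite{EKR}. Lazarovici \cite{Laz} allowed $r=N^{-\delta}$ with $\delta<1/12$. The quantum results of \cite{LP,LS,Leo} keep the ultraviolet cutoff fixed. In all these works the self-field of a charge is negligible. At the scale $r\sim1/N$ it is not, and its effect on the mass has been studied for one charge or a fixed number of them \cite{KS,Spohn}.

More is known when the interaction is electrostatic. For monokinetic data, Duerinckx and Serfaty \cite{Ser} derived the pressureless Euler--Poisson system from point charges, using a modulated energy in the spirit of \cite{Bre}. Golse and Paul \cite{GP} did the same for von Neumann's equation. The incompressible Euler equation was reached in \cite{HKI,Ros} and, from von Neumann's equation with a strong magnetic field, by Ben Porat \cite{BP1}. Relativistic Euler--Poisson flows are considered in \cite{BP3}, and non-uniform magnetic fields in \cite{BP2}. In these papers the magnetic field, if present, is external. The derivation of monokinetic equations with a \emph{self-consistent} magnetic field from quantum many-body dynamics is put forward as a further problem in \cite{BP2}. For data which are not monokinetic, even the electrostatic problem is open for classical point charges in 3D; see \cite{DJ,NN}.

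\medskip
\textbf{Main contribution of the current work.} We solve the self-consistent problem for monokinetic data, down to the scale $r\sim1/N$. We start from the von Neumann equation
\begin{equation}\label{vN}
i\hbar\partial_tR_N=[\mathscr H_N,R_N],\qquad R_N(0)=R_N^{in},
\end{equation}
where $\mathscr H_N$ is the quantization of \eqref{abraham}, that is, the semi-relativistic Pauli--Fierz Hamiltonian \eqref{H}. The target equation is
\begin{equation}\label{EM}
\left\{\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0,&&(\partial_t+u\cdot\nabla)\big(\gamma(u)u+\kappa\nabla L(u)\big)=E+u\times B,\\
&\partial_tB+\curl E=0,&&\partial_tE-\curl B=-\rho u+\textstyle\int\rho u,\\
&\dv B=0,&&\dv E=\rho-1,
\end{aligned}\right.
\end{equation}
where $\kappa=\lim\kappa_N\in[0,\infty)$ and
\begin{equation}\label{L}
L(u):=-\frac12\int_{\R^3}\frac{(1-|u|^2)\,\widehat\varphi(k)^2}{|k|^2-(u\cdot k)^2}\frac{dk}{(2\pi)^3}
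=m_\varphi\Big(-1+\sum_{n\ge1}\frac{2|u|^{2n}}{4n^2-1}\Big).
\end{equation}
Here $m_\varphi$ is the electrostatic energy of $\varphi$. For $\kappa=0$ this is the relativistic Euler--Maxwell system of a cold plasma. For $\kappa>0$ the momentum contains Abraham's electromagnetic momentum, and at small velocities the mass is $1+\frac43\kappa m_\varphi$.

Theorem \ref{main} states that \eqref{vN} converges to \eqref{EM} whenever $r\to0$, $\kappa_N\to\kappa$ and $\hbar/r\to0$. The ratio $\hbar/r$ is the Compton wavelength divided by the radius of a charge. Two cases are of particular interest.
\begin{enumerate}
\item The charge, mass and shape of the particles are fixed, so that $\kappa>0$. The number of particles tends to infinity and the physical Planck constant tends to zero, with no relation between them.
\item The fine structure constant $1/(4\pi N\hbar)$ is fixed, and $Nr\to\infty$ arbitrarily slowly.
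\end{enumerate}
Theorem \ref{classical} is the corresponding statement for \eqref{abraham}. To our knowledge these are the first mean field limits with mass renormalization in electrodynamics, classical or quantum. We do not treat spin, data which are not monokinetic, or a cutoff at the Compton wavelength.

Three points separate the proof from those of \cite{Ser,GP,BP1}.

First, the microscopic field is not close to the macroscopic one in the energy norm, because of the self-fields. We remove them by a unitary transformation of Bloch--Nordsieck--Gross type \cite{BN,Gross}. Each charge is dressed with the retarded field it would carry had it always moved with the fluid. The renormalized mass then appears as the diagonal part of the resulting pair interactions.

Second, the new pair potential is a Lorentz contracted Coulomb potential with variable coefficients. We prove for it a coercivity estimate and a commutator estimate of the kind found in \cite{Ser,NRS}. As in the stability theory of solitons \cite{Spohn} and in the semi-classical limit of \cite{Sal}, the energy of the field is modulated by its momentum.

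Third, the radiation field is controlled only in the energy norm, and it has to be evaluated at the particles, whose density is unbounded. This is possible because velocities are bounded, and because the charges which sit in a large Coulomb potential are paid for by the modulated energy (Propositions \ref{coulomb} and \ref{force}).

Section 2 introduces the modulated energy and states the results. Section 3 contains the Gronwall estimate, Section 4 the weak convergence, and Section 5 the construction of initial data. The functional inequalities are proved in Section 6, and questions of domains are settled in Section 7. Appendix A deals with symbols and with the solvability of \eqref{EM}.

\section{Preliminaries and Main Result}

Let $\Lambda=2\pi\mathbb Z^3\setminus\{0\}$, let $\mathbb P_k$ be the projection on $k^\perp$, and let
$\mathfrak h=\{f\in\ell^2(\Lambda;\mathbb C^3):k\cdot f(k)=0\}$. The Hilbert space is $\mathfrak H_N=L^2(\T^{3N})\otimes\mathfrak F$, where $\mathfrak F$ is the symmetric Fock space over $\mathfrak h$. Scalar products are antilinear in the first argument. The annihilation operators $a(f)=\sum_k\overline{f(k)}\cdot a_k$ are normalized by $[a(f),a^*(g)]=\frac\hbar N\la f,g\ra$. We put
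\[
\Phi(f)=a(f)+a^*(f),\qquad \cN(\mathsf S)=\tfrac\hbar N\,d\Gamma(\mathsf S),\qquad\text{so that}\quad \tfrac i\hbar[N\cN(\mathsf S),\Phi(f)]=\Phi(i\mathsf Sf)
\]
for symmetric $\mathsf S$. With $p_j=-i\hbar\nabla_{x_j}$ and
\[
G^m_x(k)=\frac{\widehat\varphi(rk)}{\sqrt{2|k|}}\,\mathbb P_ke_m\,e^{-ik\cdot x}\quad(m=1,2,3),\qquad
V_r(x)=\sum_{k\in\Lambda}\frac{\widehat\varphi(rk)^2}{|k|^2}e^{ik\cdot x},
\]
the Hamiltonian is
\begin{equation}\label{H}
\mathscr H_N=\sum_{j=1}^N\sqrt{1+|p_j-\Phi(G_{x_j})|^2}+\frac1N\sum_{i<j}V_r(x_i-x_j)+N\cN(|k|).
\end{equation}
It is essentially self-adjoint on the space $\mathscr S$ of smooth vectors of $\sum_j|p_j|^2+d\Gamma(|k|)$; see Section 7. For $X=(x_1,\dots,x_N)$ let $\mu=\frac1N\sum_j\delta_{x_j}$. The electric and magnetic fields are
\[
\mathbf E=\sum_k\Big(i\sqrt{\tfrac{|k|}2}\,a_ke^{ik\cdot x}+\mathrm{h.c.}\Big)-\nabla(-\Delta)^{-1}(\varphi_r\star\mu-1),\qquad
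\mathbf B=\curl\sum_k\frac{a_ke^{ik\cdot x}+\mathrm{h.c.}}{\sqrt{2|k|}} .
\]

Throughout, we fix $\kappa\ge0$ and a $C^\infty$ solution of \eqref{EM} on $[0,t_*]\times\T^3$, with $\rho\ge0$, $\sup|u|<1$ and $\int E=\int B=0$. We write $\gamma=\gamma(u)$, $\nu=\mu-\rho(t)$ and
\[
\eps=\frac\hbar r,\qquad \ell=\max(r,N^{-1/3}),\qquad \eta=\eps+\ell^2+|\kappa_N-\kappa|^2 .
\]
Positive constants $C,c,\eta_0$ depend only on $\varphi$, $\kappa$, $t_*$ and the solution, and we always assume $\eta\le\eta_0$. In particular $\kappa_N\le C$, $\hbar\le\eta$ and $1/(N\ell)\le\ell^2$. For an operator, $\re X=\frac12(X+X^*)$.

The symbol $\cD$ stands for $\partial_t$ plus $u\cdot\nabla$ in \emph{every} position variable which is present. By the continuity equation,
\begin{equation}\label{transport}
\cD\int f\,d\nu=\int\cD f\,d\nu ,
\end{equation}
and likewise for multiple integrals, with or without their diagonal terms.

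\begin{defn}
A family of smooth functions $b(t,x,k)$, $k\in\R^3$, belongs to $S^m$ if
\[
|\partial_{t,x}^\alpha\partial_k^\beta b|\le C_{\alpha\beta n}\la k\ra^{m-|\beta|}\la rk\ra^{-n}\quad\text{for all }\alpha,\beta,n,
\]
uniformly in $N,r,\hbar$. A \emph{kernel of order $m$} is a function $\mathsf b(t,x,y)=\sum_{k\in2\pi\mathbb Z^3}b(t,x,k)e^{ik\cdot(x-y)}$ with $b\in S^m$. A \emph{cloud of order $m$} is a family $g_x\in\mathfrak h$ of the form $g_x(k)=b(t,x,k)e^{-ik\cdot x}$ with $b\in S^m$. In both cases $b$ modulo $S^{m-1}$ is called the principal symbol.
\end{defn}

Functions which are singular at $k=0$ are understood to be cut off smoothly inside $|k|<1$. Thus $G$ is a cloud of order $-\frac12$. The next two lemmas are proved in Appendix A.

\begin{lem}\label{symbols}
\textup{(a)} If $b(t,x,y,k)$ and its $y$-derivatives obey the bounds of $S^m$, then $\sum_kb\,e^{ik\cdot(x-y)}$ is a kernel of order $m$ with principal symbol $b(t,x,x,k)$. In particular, if $g,g'$ are clouds of orders $m,m'$, then $\la g_x,g'_y\ra$ is a kernel of order $m+m'$.

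\textup{(b)} The order of a kernel is preserved by transposition, complex conjugation, $r\nabla_x$ and $\cD$. The order of a cloud is preserved by $r\nabla_x$ and by $\cD+i\mathsf P$, where $\mathsf P$ is defined in \eqref{P} below.

\textup{(c)} A kernel of order $-2$ is bounded by $C(|x-y|+r)^{-1}$. If its symbol vanishes for $|k|\le1/\ell$, it is bounded by $C\omega(x-y)$, where $\omega(x)=(|x|+r)^{-1}(1+|x|/\ell)^{-4}$.
\end{lem}

\begin{lem}\label{cloud}
Let $J_x=u(t,x)\cdot G_x$. There is a cloud $F$ of order $-\frac32$ such that
\begin{equation}\label{cloudeq}
i\cD F_x=|k|F_x-J_x ,
\end{equation}
and such that $F_x-J_x/(|k|-u(t,x)\cdot k)$ has order $-\frac52$.
\end{lem}

Write $B=\curl A$ and $E=-\partial_tA-\nabla\phi$, with $\dv A=0$ and $A,\phi$ of mean zero. Let
\[
\alpha(k)=\sqrt{|k|/2}\,\widehat A(k)+i\,\partial_t\widehat A(k)/\sqrt{2|k|},\qquad \alpha^r=\widehat\varphi(rk)\alpha .
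\]
Maxwell's equations give $i\partial_t\alpha^r=|k|\alpha^r-\int J_x\rho\,dx$. The dressing transformation is the unitary operator
\[
W(t)=\exp\Big(\frac N\hbar\big(a^*(z)-a(z)\big)\Big),\qquad z(t,X)=\alpha^r+\int F_x\,d\nu(x).
\]
It commutes with functions of $X$. We denote by $\la\,\cdot\,\ra$ the expectation in the dressed state $W^*R_N(t)W$, and we set
\[
\Pi_j=W^*\big(p_j-\Phi(G_{x_j})\big)W,\qquad T_j=\sqrt{1+|\Pi_j|^2},\qquad h_j=T_j-\re\big(u(x_j)\cdot\Pi_j\big)-\gamma^{-1}(x_j).
\]
Classically $h_j\ge0$, with equality exactly when the velocity of the $j$-th charge is $u(x_j)$.

The photon momentum in the direction of $u$ is the symmetric operator $\mathsf P$ on $\mathfrak h$ with matrix
\begin{equation}\label{P}
\mathsf P(k,k')=\tfrac12\sqrt{|k||k'|}\;\widehat u(k-k')\cdot\Big(\frac k{|k|}+\frac{k'}{|k'|}\Big)\mathbb P_k\mathbb P_{k'} .
\end{equation}
By Plancherel's identity, $\pm\mathsf P\le\|u\|_\infty|k|$. For a kernel $\mathsf b$ we put
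\[
\cQ[\mathsf b]=\iint\mathsf b\,d\nu\,d\nu-\frac1{N^2}\sum_j\mathsf b(x_j,x_j),\qquad
\mathsf b[\nu]_j=\frac1N\sum_{i\ne j}\mathsf b(x_j,x_i)-\int\mathsf b(x_j,y)\rho(y)\,dy .
\]
Finally, let
\[
\mathsf v(x,y)=\tfrac12V_r(x-y)-\re\la F_x,J_y\ra,\qquad \cM=k_0\sum_{0<|k|\le k_0}|\widehat\nu(k)|^2,
\]
where $k_0$ is the constant of Proposition \ref{coulomb}. The \emph{modulated energy} is
\begin{equation}\label{ME}
\cE(t)=\la\mathbb E(t)\ra,\qquad \mathbb E=\frac1N\sum_jh_j+\cN(|k|-\mathsf P)+\cQ[\mathsf v]+\cM .
\end{equation}

We now state the functional inequalities. With $w_k=|k|^{-1}(1+\ell^2|k|^2)^{-1/2}$, let
\[
\|\nu\|_\ell^2=\sum_{k\in\Lambda}w_k^2|\widehat\nu(k)|^2,\qquad
\cS=\frac1{N^2}\sum_{i\ne j}\frac{\mathbf 1_{|x_i-x_j|\le\ell}}{|x_i-x_j|+r},\qquad
\cF=\|\nu\|_\ell^2+\cS+\ell^2 .
\]
Let $\mathsf u(x-y)$ be the kernel with symbol $\widehat\varphi(rk)^2/(1+|k|^2)$. It is a smeared Yukawa potential. Since $\varphi\ge0$, it is bounded above and below by multiples of $(|x|+r)^{-1}$, and $|\nabla\mathsf u|\le C\mathsf u/r$ by Lemma \ref{symbols}. We measure the crowding around $x_j$ by $U_j=\frac1N\sum_{i\ne j}\mathsf u(x_j-x_i)$.

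\begin{prop}\label{coulomb}
There are constants $k_0$ and $U_*$ such that, for every real kernel $\mathsf b$ of order $-2$ and every $X$,
\begin{gather}
|\cQ[\mathsf b]|\le C\cF,\label{c1}\\
\frac1N\sum_j\Big(\frac{|\mathsf b[\nu]_j|^2}{1+U_j}+(1+U_j)\mathbf 1_{U_j\ge U_*}\Big)\le C\cF,\label{c2}\\
\cQ[\mathsf v]+\cM\ge c\cF-C\ell^2.\label{c3}
\end{gather}
\end{prop}

To handle the square root we use the resolvent $\cR_s=(T_j^2+s)^{-1}$. Given a unit vector $\psi\in\mathscr S$, we define for (vectors of) operators $X,X'$
\[
(X,X')_j=\frac1\pi\int_0^\infty\re\la X\cR_s\psi,X'\cR_s\psi\ra\sqrt s\,ds,\qquad \|X\|_j^2=(X,X)_j ,
\]
and we extend this linearly to mixed states. The classical counterpart is $X\cdot X'/(2T_j)$. We also use the vectors with four components
\[
\bP_j=(1,\Pi_j),\qquad \bn=(\gamma^{-1},u),\qquad \bZ_j=\bP_j-\bn(x_j)T_j ,
\]
and we identify $Y\in\R^3$ with $(0,Y)$. Note that $|\bn|=1$. It will turn out that $\cE$ is equivalent, up to $O(\eta)$, to
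\[
\cE^+=\frac1N\sum_j\|\bZ_j\|_j^2+\big\la\cN(|k|)+\cF\big\ra+\eta .
\]

\begin{prop}\label{force}
Let $Y_j=\mathsf e(x_j)+\mathsf b[\nu]_j+\Phi(g_{x_j})$, where $\mathsf e$ is a smooth real function with $\|\mathsf e\|_{C^1}\le C\sqrt\eta$, $\mathsf b$ is a real kernel of order $-2$, and $g$ is a cloud of order $-\frac12$, each with three components. Then
\[
\frac1N\sum_j\big|(\bZ_j,Y_j)_j\big|\le C\cE^+ .
\]
\end{prop}

The \emph{current} $J_N$ of $R_N(t)$ is defined by $\int\zeta\cdot J_N=\frac2N\sum_j(\Pi_j,\zeta(x_j))_j$. This is minus the derivative of the energy per particle with respect to an external vector potential $\zeta$, and it does not depend on the dressing. We say that a density operator has finite energy if $\trace(\sqrt R\,\mathscr H_N\sqrt R)<\infty$.

\begin{thm}\label{main}
Let $(\rho,u,E,B)$ be a smooth solution of \eqref{EM} on $[0,t_*]$ as above. There are $C,\eta_0>0$ with the following property. Suppose that
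\[
\eta=\frac\hbar r+\max(r^2,N^{-2/3})+\Big|\frac1{Nr}-\kappa\Big|^2\le\eta_0 ,
\]
and let $R_N(t)$ solve \eqref{vN}, where $R_N^{in}$ is any density operator of finite energy. Then for $0\le t\le t_*$
\begin{equation}\label{gronwall}
-C\eta\le\cE(t)\le C\big(|\cE(0)|+\eta\big).
\end{equation}
Furthermore, for every $\zeta\in C^\infty(\T^3;\R^3)$,
\begin{multline}\label{weak}
\trace\Big(\Big[\Big|\int\zeta\,d(\mu-\rho)\Big|^2+\Big|\int\zeta\cdot(\mathbf E-E)\Big|^2+\Big|\int\zeta\cdot(\mathbf B-B)\Big|^2\Big]R_N(t)\Big)\\
+\Big|\int\zeta\cdot(J_N-\rho u)\Big|^2\le C_\zeta\big(|\cE(0)|+\eta\big).
\end{multline}
Finally, there are symmetric density operators $R_N^{in}$ for which $|\cE(0)|\le C\eta$.
\end{thm}

\begin{rem}
No symmetry of $R_N^{in}$ is assumed, so the theorem applies to fermions and to bosons. Section 5 gives pure states of either statistics with $|\cE(0)|\le C\eta$ when $N\hbar$ is bounded, which includes both cases listed in the introduction. The density $\rho$ may vanish. Smooth solutions of \eqref{EM} exist locally in time; see Appendix A.
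\end{rem}

The system \eqref{abraham}, written in the Coulomb gauge, is the Hamiltonian system of \eqref{H}, with $a$ a sequence and $\frac i\hbar[\cdot,\cdot]$ replaced by the Poisson bracket. Then $W$ is the canonical transformation given by \eqref{weyl} and \eqref{Pi}, and \eqref{ME} is a function on phase space.

\begin{thm}\label{classical}
The estimates \eqref{gronwall} and \eqref{weak} hold, with $\hbar=0$ and without expectations, for every finite energy solution of \eqref{abraham}.
\end{thm}

\section{Gronwall Estimate}

In this section we compute with a pure state whose dressed wave function $\psi$ belongs to $\mathscr S$. Section 7 shows that this suffices. We need some rules for the square root. The index $j$ is omitted.

\begin{lem}\label{rules}
For smooth $f$ one has $\|[T,f(x)]\|\le C_f\hbar$. The operator $\frac1\pi\int_0^\infty\cR_s\Pi^m\cR_s\sqrt s\,ds$ has norm at most $\frac12$. Moreover,
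\begin{gather}
2(T,X)=\la X\ra\quad\text{for symmetric }X,\qquad \|\bP\|^2=\|T\|^2=\tfrac12\la T\ra,\qquad\|1\|\le1,\label{r1}\\
\|T\|\le C(1+\|\bZ\|),\qquad \la h\ra=\|\bZ\|^2+O(\hbar)(1+\|\bZ\|),\label{r2}
\end{gather}
where the norms in \eqref{r1} and \eqref{r2} are $\|\cdot\|_j$.
\end{lem}

\begin{proof}
Since $\|\Pi\phi\|\le\|T\phi\|$, the Heinz inequality gives $\pm q\cdot\Pi\le|q|T$ for $q\in\R^3$. For $q\in\Lambda$ it follows that $e^{-iq\cdot x}T^2e^{iq\cdot x}\le(T+\hbar|q|)^2$. The square root is operator monotone, and $q$ may be replaced by $-q$. Hence $\|[T,e^{iq\cdot x}]\|\le\hbar|q|$, and the first claim follows by Fourier expansion.

The identity $\frac1\pi\int_0^\infty(b^2+s)^{-1}(b'^2+s)^{-1}\sqrt s\,ds=(b+b')^{-1}$ and the spectral theorem give \eqref{r1}. Together with $\pm\Pi^m\le T$ they give the second claim. Next, $\|\bZ\|\ge\|\Pi\|-\|u\|_\infty\|T\|\ge(1-\|u\|_\infty)\|T\|-1$. Finally, $\|\bZ\|^2=\la T\ra-2(T,\bn\cdot\bP)$, and $\bn\cdot\bP$ differs from $T-h$ by a function of size $O(\hbar)$.
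\end{proof}

By \eqref{r2}, \eqref{c1}, \eqref{c3} and the bound $\pm\mathsf P\le\|u\|_\infty|k|$,
\begin{equation}\label{equiv}
c\,\cE^+-C\eta\le\cE\le C\cE^+ .
\end{equation}

\noindent\textit{Proof of \eqref{gronwall}.} \textbf{Step 1. The dressed Hamiltonian.}
Let $\cJ=\int J_x\,d\mu$. By \eqref{transport}, \eqref{cloudeq} and the equation for $\alpha^r$,
\begin{equation}\label{zeq}
i\cD z=|k|z-\cJ .
\end{equation}
If $\partial$ is a derivative in $t$ or $X$, the Weyl relations give
\begin{equation}\label{weyl}
W^*a(f)W=a(f)+\la f,z\ra,\qquad -i\hbar W^*\partial W=N\big(-\Phi(i\partial z)+\im\la z,\partial z\ra\big).
\end{equation}
Therefore, with the cloud $\widetilde G=G+i\nabla_xF$ of order $-\frac12$,
\begin{equation}\label{Pi}
\Pi_j=p_j-\Phi(\widetilde G_{x_j})-2\re\la G_{x_j},z\ra+\im\la z,\nabla F_{x_j}\ra .
\end{equation}
The dressed state evolves with the Hamiltonian $\widetilde{\mathscr H}=W^*\mathscr H_NW-i\hbar W^*\partial_tW$, which equals
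\[
\sum_jT_j+\frac1N\sum_{i<j}V_r(x_i-x_j)+N\Big(\cN(|k|)+\Phi(|k|z-i\partial_tz)+\la z,|k|z\ra+\im\la z,\partial_tz\ra\Big).
\]
Insert $T_j=h_j+\re(u(x_j)\cdot\Pi_j)+\gamma^{-1}(x_j)$ and \eqref{Pi}. The terms which are linear in the field add up to $N\Phi(|k|z-\cJ-i\cD z)=0$. The scalar terms containing $z$ add up to
\[
N\big(\la z,|k|z\ra-2\re\la z,\cJ\ra+\im\la z,\cD z\ra\big)=-N\re\la z,\cJ\ra,
\]
again by \eqref{zeq}. Hence
\begin{equation}\label{Ht}
\widetilde{\mathscr H}=\sum_j\Big(h_j+\re(u(x_j)\cdot p_j)+\gamma^{-1}(x_j)\Big)+N\cN(|k|)+\frac1N\sum_{i<j}V_r(x_i-x_j)-N\re\la z,\cJ\ra .
\end{equation}

\textbf{Step 2. Rearrangement of terms.}
We separate the mean field, the self-interaction and the fluctuation. A superscript $r$ on $A,\phi,E,B$ denotes convolution with $\varphi_r\star\varphi_r$. Thus $2\re\la G_x,\alpha^r\ra=A^r(x)$ and $V_r\star\rho=\phi^r$. Let $\theta(t,x)=\im\la\alpha^r,F_x\ra$, which is smooth uniformly in $r$. The equations for $\alpha^r$ and $F$ give
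\[
\cD\theta=\re\la\alpha^r,J_x\ra-\re\Big\la F_x,\int J_y\rho(y)\,dy\Big\ra .
\]
Introduce the kernel $\mathsf a(x,y)=2\re\la G_x,F_y\ra-\im\la F_y,\nabla F_x\ra$ of order $-2$, and the functions
\[
\mathsf A(x)=A^r-\nabla\theta+\tfrac1N\mathsf a(x,x),\qquad
\mathsf V(x)=\phi^r-u\cdot A^r+\cD\theta+\tfrac1N\mathsf v(x,x).
\]
Substituting $\mu=\rho+\nu$ in \eqref{Pi} and \eqref{Ht}, we find
\begin{equation}\label{Pi2}
\Pi_j=p_j-\mathsf A(x_j)-\mathsf a[\nu]_j-\Phi(\widetilde G_{x_j})
\end{equation}
and, up to a constant depending on $t$,
\begin{equation}\label{split}
\widetilde{\mathscr H}=N\mathbb E+\mathbb G,\qquad
\mathbb G=\sum_j\Big(\re(u(x_j)\cdot p_j)+(\gamma^{-1}+\mathsf V)(x_j)\Big)+N\cN(\mathsf P)-N\cM .
\end{equation}
Since $\mathbb E$ commutes with itself,
\begin{equation}\label{dE}
\dot\cE=\la\delta\mathbb E\ra,\qquad \delta X:=\partial_tX+\tfrac i\hbar[\mathbb G,X].
\end{equation}
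The derivation $\delta$ acts as $\cD$ on functions of $(t,X)$. Writing $((\nabla u)\xi)^m=\sum_n\partial_mu^n\xi^n$, we also have
\begin{equation}\label{deltas}
\delta\Phi(g_{x_j})=\Phi\big((\cD+i\mathsf P)g_{x_j}\big),\qquad
\delta p_j=-\re\big((\nabla u)p_j\big)-\nabla(\gamma^{-1}+\mathsf V)(x_j)+N\nabla_{x_j}\cM .
\end{equation}

\textbf{Step 3. The force, and the renormalization of the mass.}
Let $\cL\xi=\cD\xi+(\nabla u)\xi$. By \eqref{Pi2}, \eqref{deltas} and \eqref{transport},
\begin{equation}\label{dPi}
\delta\Pi_j=\cD(\gamma u)-\re\big((\nabla u)(\Pi_j-\gamma u)\big)+Y_j ,
\end{equation}
where functions are evaluated at $x_j$ and
\[
Y_j=\mathsf e(x_j)-(\cL\mathsf a)[\nu]_j+N\nabla_{x_j}\cM-\Phi\big((\cL+i\mathsf P)\widetilde G_{x_j}\big),\qquad
\mathsf e=-\cL(\gamma u+\mathsf A)-\nabla(\gamma^{-1}+\mathsf V).
\]
By Lemma \ref{symbols}, $\cL\mathsf a$ has order $-2$ and $(\cL+i\mathsf P)\widetilde G$ has order $-\frac12$. Also $N\nabla_{x_j}\cM=\mathsf b[\nu]_j$ for an odd trigonometric polynomial $\mathsf b(x-y)$. So $Y_j$ has the form required in Proposition \ref{force}, provided that
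\begin{equation}\label{residual}
\|\mathsf e\|_{C^1}\le C\sqrt\eta .
\end{equation}

To prove \eqref{residual}, let
\[
\lambda(u,k)=\frac{|\mathbb P_ku|^2}{2|k|(|k|-u\cdot k)}-\frac1{2|k|^2}.
\]
Its even part in $k$ is $-\frac12(1-|u|^2)/(|k|^2-(u\cdot k)^2)$, and
\[
\nabla_u\lambda=\frac{\mathbb P_ku}{|k|(|k|-u\cdot k)}+\frac{k\,|\mathbb P_ku|^2}{2|k|(|k|-u\cdot k)^2}.
\]
By Lemma \ref{cloud}, the principal symbols of $\mathsf v$ and $\mathsf a$ are the even parts of $-\widehat\varphi(rk)^2\lambda$ and $\widehat\varphi(rk)^2\nabla_u\lambda$. The two terms of $\nabla_u\lambda$ come from the two terms of $\mathsf a$. On the diagonal, the symbols of order $-3$ and the replacement of sums by integrals contribute at most $C\sum_k\la k\ra^{-3}\la rk\ra^{-1}\le C\log N$. Hence, in $C^2_{t,x}$,
\[
\tfrac1N\mathsf v(x,x)=-\kappa_NL(u)+O\big(\tfrac{\log N}N\big),\qquad
\tfrac1N\mathsf a(x,x)=\kappa_N(\nabla L)(u)+O\big(\tfrac{\log N}N\big).
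\]
Now use the identities
\begin{gather*}
\cL(\gamma u)+\nabla\gamma^{-1}=\cD(\gamma u),\qquad \cL\big((\nabla L)(u)\big)-\nabla_x\big(L(u)\big)=\cD\big((\nabla L)(u)\big),\\
\cL\nabla\theta=\nabla\cD\theta,\qquad \cL A^r+\nabla(\phi^r-u\cdot A^r)=-E^r-u\times B^r .
\end{gather*}
They give
\[
\mathsf e=E^r+u\times B^r-\cD\big(\gamma u+\kappa_N(\nabla L)(u)\big)+O\big(\tfrac{\log N}N\big).
\]
By the momentum equation in \eqref{EM}, this is $O(r^2+|\kappa_N-\kappa|+N^{-1}\log N)$ in $C^1$, which proves \eqref{residual}.

\textbf{Step 4. Calculation of $\delta h_j$.}
We omit the index $j$. We write $\approx$ for equality up to $O(\hbar)(1+\|\bZ\|)$. Define the $4\times4$ matrix $M(t,x)$ by
$M(\xi_0,\xi)=(0,\ \xi_0\cL(\gamma u)-(\nabla u)\xi)$. Then \eqref{dPi} says that $\delta\bP=M\bP+Y$, up to a function of size $O(\hbar)$. Moreover $M(\gamma\bn)=\cD(\gamma\bn)$, that is,
\[
M\bn=\cD\bn+\beta\bn,\qquad\beta=\cD\log\gamma .
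\]
The resolvent formula for the square root gives $\delta T=\frac1\pi\int\cR_s\,\delta(T^2)\,\cR_s\sqrt s\,ds$, so that $\la\delta T\ra=2(\bP,\delta\bP)$. By \eqref{r1},
\[
\la\delta(T-h)\ra\approx2\big(T,\ \bn\cdot(M\bP+Y)+\cD\bn\cdot\bP\big).
\]
Since $\cD\bn\cdot\bn=0$ and $M\bP=M\bZ+(\cD\bn+\beta\bn)T$, we obtain
\[
\la\delta h\ra\approx2(\bZ,M\bP+Y)-2\big((\cD\bn)T,\bZ\big)=2(\bZ,M\bZ)+2(\bZ,\beta\bn T)+2(\bZ,Y).
\]
The middle term equals $(\bP,\beta\bP)-(T,\beta T)-(\bZ,\beta\bZ)$. As $(\bP,\bP\beta)=(T,T\beta)$, Lemma \ref{rules} shows that $(\bP,\beta\bP)\approx(T,\beta T)$. Consequently
\begin{equation}\label{dh}
|\la\delta h_j\ra|\le C\|\bZ_j\|_j^2+2|(\bZ_j,Y_j)_j|+C\hbar .
\end{equation}

\textbf{Step 5. Gronwall inequality and conclusion.}
By \eqref{dh} and Proposition \ref{force}, $\frac1N\sum_j|\la\delta h_j\ra|\le C\cE^+$. Next,
\[
\delta\cN(|k|-\mathsf P)=\cN\big(i[\mathsf P,|k|]-\partial_t\mathsf P\big).
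\]
The matrix of the operator in parentheses is bounded by $C\sqrt{|k||k'|}\la k-k'\ra^{-4}$. By Schur's test this term lies between $\pm C\cN(|k|)$.

Finally, $\delta\cQ[\mathsf v]=\cQ[\cD\mathsf v]$, and $\cD\mathsf v$ has order $-2$, so $|\delta\cQ[\mathsf v]|\le C\cF$ by \eqref{c1}. Also $|\delta\cM|\le C\cF$, because $|\int f\,d\nu|\le C\|f\|_{H^2}\|\nu\|_\ell$. With \eqref{dE} and \eqref{equiv} we arrive at
\begin{equation}\label{final}
|\dot\cE|\le C\cE^+\le C'(\cE+C\eta).
\end{equation}
Gronwall's lemma and \eqref{equiv} give \eqref{gronwall}. They also give
\begin{equation}\label{Eplus}
\cE^+(t)\le C\big(|\cE(0)|+\eta\big),\qquad 0\le t\le t_* .
\end{equation}
\hfill$\square$

\section{Weak Convergence}

We deduce \eqref{weak} from \eqref{Eplus}. First, $|\int\zeta\,d\nu|^2\le C_\zeta\cF$. Next, \eqref{r1} gives
\[
\int\zeta\cdot(J_N-\rho u)=\frac2N\sum_j\big(\bZ_j,\zeta(x_j)\big)_j+\Big\la\int\zeta\cdot u\,d\nu\Big\ra ,
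\]
and the square of the right hand side is at most $C_\zeta\cE^+$.

The smeared magnetic field and the smeared transverse electric field have the form $\Phi(f)$, with a rapidly decreasing $f$ which depends only on $\zeta$. Their classical counterparts are $2\re\la f,\alpha\ra$. By \eqref{weyl},
\[
W^*\Phi(f)W-2\re\la f,\alpha\ra=\Phi(f)+2\re\int\la f,F_x\ra\,d\nu(x)+O(r^2).
\]
Here $\la\Phi(f)^2\ra\le C\|f\|^2(\la\cN(|k|)\ra+\hbar/N)$, and $x\mapsto\la f,F_x\ra$ is smooth uniformly in $r$. The longitudinal part of $\int\zeta\cdot(\mathbf E-E)$ is also the integral of a uniformly smooth function against $\nu$, up to $O(r^2)$. This proves \eqref{weak}. \hfill$\square$

\section{Typicality of the Assumption $\cE(0)\to0$}

All quantities in this section are taken at $t=0$.

\textbf{Step 1. A local upper bound.}
Expand $\|(T\gamma^{-1/2}-\gamma^{1/2})\psi\|^2\ge0$ and use Lemma \ref{rules}. This gives $2\la T\ra\le\|T\gamma^{-1/2}\psi\|^2+\la\gamma\ra+C\hbar$. Since $T^2=1+|\Pi|^2$ and $\gamma-\gamma|u|^2=\gamma^{-1}$, completing the square yields
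\[
\la h\ra\le\tfrac12\|(\Pi-\gamma u)\gamma^{-1/2}\psi\|^2+C\hbar\le\|(\Pi-\gamma u)\psi\|^2+C\hbar .
\]
Let $\xi=\gamma u+\mathsf A$, which is Lipschitz uniformly in the parameters. Take $\psi=\Psi\otimes\Omega$, where $\Omega$ is the photon vacuum. Then $\|\Phi(\widetilde G_x)\Omega\|^2\le C\hbar/(Nr^2)\le C\eps$. By \eqref{Pi2} and \eqref{c1}, the state $W\psi$ satisfies
\begin{equation}\label{upper}
\cE(0)\le\frac CN\sum_j\Big(\|(p_j-\xi(x_j))\Psi\|^2+\|\mathsf a[\nu]_j\Psi\|^2\Big)+C\la\Psi,\cF\Psi\ra+C\eta .
\end{equation}

\textbf{Step 2. Wave packets.}
Fix a real $\chi\in C_0^\infty(B_1)$ with $\|\chi\|_2=1$, and for small $s$ let
\[
\phi_y(x)=s^{-3/2}\chi\Big(\frac{x-y}s\Big)e^{i\xi(y)\cdot(x-y)/\hbar}.
\]
Then $\|(p-\xi)\phi_y\|^2\le C(s^2+\hbar^2/s^2)$. Let $\Psi=\phi_{y_1}\otimes\dots\otimes\phi_{y_N}$, and average over independent $y_j$ of law $\rho$. The positions $x_j$ are then independent, with a density which differs from $\rho$ by $O(s)$ in $L^\infty$. By Lemma \ref{symbols}(c), $\mathsf a(x,\cdot)$ is bounded in $L^2$. Hence the averages of $|\mathsf a[\nu]_j|^2$, $\|\nu\|_\ell^2$ and $\cS$ are at most $C(s^2+\frac1N)$, $C(s^2+\frac1{N\ell})$ and $C\ell^2$, respectively. The average of the right hand side of \eqref{upper} is therefore at most $C(\eta+s^2+\hbar^2/s^2)$.

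With $s=\sqrt\hbar$, the averaged state is a symmetric density operator with $\cE(0)\le C\eta$. Together with the lower bound in \eqref{gronwall}, this proves the last assertion of Theorem \ref{main}.

\textbf{Step 3. Fermions and bosons.}
Take $s=cN^{-2/3}$. With probability at least $\frac12$ the packets have disjoint supports. Among these configurations there is one for which the right hand side of \eqref{upper} is at most twice its average. That expression is local and symmetric in $X$, so it does not change when $\Psi$ is symmetrized or antisymmetrized and then normalized. As $W$ commutes with permutations, we obtain pure states of either statistics with $|\cE(0)|\le C(\eta+\hbar^2N^{4/3})$. This is $O(\eta)$ when $N\hbar$ is bounded.

\section{The Functional Inequalities}

\noindent\textit{Proof of Proposition \ref{coulomb}.} \textbf{Step 1. Splitting at the scale $\ell$.}
Let $s_j=\frac1N\sum_{i\ne j}\omega(x_i-x_j)$. Divide $\T^3$ into equal cubes $Q$ whose diameter lies between $\ell/2$ and $\ell$, and let $n_Q$ be the number of particles in $Q$. Pairs at distance larger than $\ell$ contribute at most $C(N^2\ell)^{-1}\sum_Qn_Q^2$ to $\frac1N\sum_js_j$. Since $\sum_Qn_Q(n_Q-1)\le2N^2\ell\,\cS$, we get
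\begin{equation}\label{short}
\frac1N\sum_js_j\le C(\cS+\ell^2),\qquad\int\omega\le C\ell^2 .
\end{equation}
Multiply the symbol of $\mathsf b$ by $\chi(\ell k)$, where $\chi\in C_0^\infty(B_2)$ is radial and equal to $1$ on $B_1$. Call the resulting kernel $\mathsf b^<$, and let
\[
f=\int\mathsf b^<(\cdot,y)\,d\nu(y),\qquad \widetilde f=(1-\ell^2\Delta)f .
\]
We have $|\mathsf b^<|\le C/\ell$ and $|\mathsf b-\mathsf b^<|\le C\omega$. Therefore
\begin{equation}\label{lowhigh}
\mathsf b[\nu]_j=f(x_j)+O(s_j+\ell^2),\qquad \cQ[\mathsf b]=\int f\,d\nu+O(\cS+\ell^2).
\end{equation}
The Fourier coefficients of the symbol in $x$ decrease rapidly, so Schur's test gives $\|\widetilde f\|_{H^1}\le C\|\nu\|_\ell$. Since $|\int f\,d\nu|\le\|\widetilde f\|_{H^1}\|\nu\|_\ell$, inequality \eqref{c1} follows.

If $\mathsf b$ has order $-3$, then $\|\widetilde f\|_{H^1}\le C\|\nu\|_{H^{-2}}$ and $|\mathsf b-\mathsf b^<|\le C\ell\omega$. In this case
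\begin{equation}\label{lower}
|\cQ[\mathsf b]|\le C\big(\cF^{1/2}\|\nu\|_{H^{-2}}+\ell\cF+\ell^2\big).
\end{equation}

\textbf{Step 2. Proof of \eqref{c2}.}
The function $\Gamma(s)=\sqrt{1+s^2}-1$ is convex, $1$-Lipschitz, and comparable to $s^2/(1+|s|)$. The operator $(1-\ell^2\Delta)^{-1}$ is convolution with a probability density. By Jensen's inequality,
\[
\int\Gamma(f)\,d\mu\le\int\Gamma(\widetilde f)\,(1-\ell^2\Delta)^{-1}(\rho+\nu)
\le\|\rho\|_\infty\|\widetilde f\|_2^2+\|\nabla\widetilde f\|_2\|\nu\|_\ell\le C\cF .
\]
By \eqref{short} and \eqref{lowhigh}, it follows that $\frac1N\sum_j\Gamma(\mathsf b[\nu]_j)\le C\cF$. Lemma \ref{symbols}(c) gives $|\mathsf b[\nu]_j|\le C(1+U_j)$, so the first term in \eqref{c2} is at most $C\Gamma(\mathsf b[\nu]_j)$.

For the second term take $U_*=1+2\|\rho\|_\infty$. Since $U_j\le\mathsf u[\nu]_j+\|\rho\|_\infty$, we have $1+U_j\le C\Gamma(\mathsf u[\nu]_j)$ whenever $U_j\ge U_*$.

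\textbf{Step 3. Proof of \eqref{c3}.}
Let $q=|k|^2-(u(x)\cdot k)^2$, so that $c|k|^2\le q\le|k|^2$. By Lemma \ref{cloud}, the principal symbol of $\mathsf v$ is
\[
\frac{\widehat\varphi(rk)^2}{2\gamma^2q}=\frac{\widehat\varphi(rk)^2}{2\gamma^2(q+\ell^{-2})}+\frac{\widehat\varphi(rk)^2}{2\gamma^2q(1+\ell^2q)} .
\]
In the first term we may restore the mode $k=0$, at a cost $O(\ell^2)$. The inverse Fourier transform of $(q+\ell^{-2})^{-1}$ on $\R^3$ is $\gamma e^{-|y|_u/\ell}/(4\pi|y|_u)$, where $|y|_u$ is a norm with $|y|\le|y|_u\le\gamma|y|$. Recall that $\varphi\ge0$ and $r\le\ell$. The first kernel is thus at least $c\mathbf 1_{|x-y|\le\ell}/(|x-y|+r)$, and its integral in either variable is $O(\ell^2)$. It contributes at least $c\cS-C\ell^2$ to $\cQ[\mathsf v]$.

For small $c$, the second term equals $c\,\widehat\varphi(rk)^2w_k^2+\tau(x,k)^2$ with a real $\tau\in S^{-1}$ satisfying $|\tau|\le Cw_k$. By Lemma \ref{symbols}(a) we may replace $\tau(x,k)^2$ by $\tau(x,k)\tau(y,k)$, up to a kernel of order $-3$. The resulting kernel is positive definite. The diagonal terms are bounded by $\frac CN\sum_kw_k^2\le C\ell^2$. Together with \eqref{lower}, this gives
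\[
\cQ[\mathsf v]\ge c\cS+c\sum_k\widehat\varphi(rk)^2w_k^2|\widehat\nu(k)|^2-C\big(\cF^{1/2}\|\nu\|_{H^{-2}}+\ell\cF+\ell^2\big).
\]
Since $\widehat\varphi(0)=1$ and $r\le\ell$, we have $w_k^2\le C\widehat\varphi(rk)^2w_k^2+C\ell^2(1+\ell^2|k|^2)^{-2}$. The last multiplier is the Fourier transform of $e^{-|x|/\ell}/(8\pi\ell)$, so by \eqref{short} its quadratic form at $\nu$ is at most $C(\cS+\ell^2)$. The two positive terms above are therefore at least $c\cF-C\ell^2$. Finally,
\[
\|\nu\|_{H^{-2}}^2\le k_0^{-1}\cM+(k_0^{-2}+\ell^2)\cF .
\]
Young's inequality gives \eqref{c3} for $k_0$ large and $\eta_0$ small. \hfill$\square$

\medskip
For Proposition \ref{force} we need a weighted resolvent bound of Combes--Thomas type. The weight $\Theta$ takes values in the tensor product of $\mathfrak H_N$ with an auxiliary Hilbert space, and $\Pi$ acts on the first factor.

\begin{lem}\label{CT}
Suppose that $\|[\Pi,\Theta]\phi\|\le\frac1{10}\|\Theta\phi\|$ for all $\phi\in\mathscr S$. Then
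\begin{equation}\label{ct1}
(1+s)\|\Theta\cR_s\psi\|+(1+s)^{1/2}\|\Theta\Pi\cR_s\psi\|\le C\|\Theta\psi\| .
\end{equation}
If in addition $X$ and $X'$ satisfy $\|X\phi\|+\|[\Pi,X]\phi\|\le C\|\Theta\phi\|$, and the same with $X'$, then
\begin{equation}\label{ct2}
\|X\|_j^2+|(X\Pi^m,X')_j|\le C\|\Theta\psi\|^2 .
\end{equation}
\end{lem}

\begin{proof}
For $\phi=\cR_s\psi$ we have $(T^2+s)\Theta\phi=\Theta\psi+\Pi\cdot[\Pi,\Theta]\phi+[\Pi,\Theta]\cdot\Pi\phi$. Take the scalar product with $\Theta\phi$, and use $\|\Theta\Pi\phi\|\le\|\Pi\Theta\phi\|+\frac1{10}\|\Theta\phi\|$. This gives
\[
\|\Pi\Theta\phi\|^2+(1+s)\|\Theta\phi\|^2\le2\|\Theta\phi\|\,\|\Theta\psi\| ,
\]
which implies \eqref{ct1} and the bound on $\|X\|_j$.

Next, $[X,\cR_s]=\cR_s(\Pi\cdot[\Pi,X]+[\Pi,X]\cdot\Pi)\cR_s$, while $\|\Pi\cR_s\|\le(1+s)^{-1/2}$ and $\|\Pi\cR_s\Pi\|\le1$. Hence \eqref{ct1} gives
\[
\|(X\Pi\cR_s-\Pi\cR_sX)\psi\|\le\frac{C\|\Theta\psi\|}{1+s},\qquad
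\|[X',\cR_s]\psi\|\le\frac{C\|\Theta\psi\|}{(1+s)^{3/2}} .
\]
Therefore $\la X\Pi^m\cR_s\psi,X'\cR_s\psi\ra=\la X\psi,\cR_s\Pi^m\cR_sX'\psi\ra+O((1+s)^{-2})\|\Theta\psi\|^2$. Integrate against $\sqrt s\,ds$ and apply Lemma \ref{rules} to the first term.
\end{proof}

\noindent\textit{Proof of Proposition \ref{force}.} Let $\sigma_j=(1+U_j)^{1/2}$.

\textbf{Step 1. The field at the particles.}
We claim that for every cloud $g$ of order $-\frac12$ and every $y\in\T^3$,
\begin{equation}\label{bessel}
\frac1N\sum_j\sigma_j^{-2}\,a^*(g_{x_j+y})\,a(g_{x_j+y})\le C\cN(|k|).
\end{equation}
Fix $X$, and let $\xi_j=N^{-1/2}\sigma_j^{-1}|k|^{-1/2}g_{x_j+y}$. By Lemma \ref{symbols}, $|\la\xi_i,\xi_j\ra|\le C\mathsf u(x_i-x_j)/(N\sigma_i\sigma_j)$. Thus
\[
\sum_i|\la\xi_i,\xi_j\ra|\,\sigma_i\le C(U_j+\kappa_N)/\sigma_j\le C\sigma_j .
\]
By Schur's test the Gram matrix of the $\xi_j$ is bounded, so $\sum_j|\xi_j\ra\la\xi_j|\le C$. Conjugation with $|k|^{1/2}$ and second quantization give \eqref{bessel}.

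\textbf{Step 2. The weight.}
Let $\chi_j=\chi(U_j/U_*)$, where $0\le\chi\le1$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
f_j=(1-\chi_j)\sigma_j,\qquad b_j=\sigma_j^{-1}\big(\mathsf e(x_j)+\mathsf b[\nu]_j\big).
\]
By Lemma \ref{symbols}, the $x_j$-gradients of $\sigma_j$, $f_j$ and $b_j$ are bounded by $C\sigma_j/r$. Let $\varpi$ be the periodization of $r^{-3}(1+|x|^2/r^2)^{-2}$, so that $|\nabla\varpi|\le C\varpi/r$. Let $\Theta_j$ be the operator whose components are $f_j$, $b_j$, $\sqrt\eps\,\sigma_j$ and
\[
\varpi(x_j-y)^{1/2}\,\sigma_j^{-1}\,a\big((r\partial_y)^\alpha g_y\big),\qquad y\in\T^3,\quad|\alpha|\le3,
\]
the latter being square integrated in $y$. The commutator of $a((r\partial)^\alpha g_y)$ with $\Phi(\widetilde G_x)$ is a function of size $O(\hbar/(Nr^2))=O(\eps)$. In view of \eqref{Pi2},
\[
\|[\Pi_j,\Theta_j]\phi\|\le C\eps\big(\|\Theta_j\phi\|+\|\sigma_j\phi\|\big)\le C\sqrt\eps\,\|\Theta_j\phi\| .
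\]
So Lemma \ref{CT} applies if $\eta_0$ is small. By \eqref{c2}, and by \eqref{bessel} after the substitution $y\to x_j+y$,
\begin{equation}\label{sumtheta}
\frac1N\sum_j\|\Theta_j\psi\|^2\le C\big(\la\cF\ra+\la\cN(|k|)\ra+\eps+\|\mathsf e\|_\infty^2\big)\le C\cE^+ .
\end{equation}

The operators $f_j$ and $\sigma_j^{-1}Y_j$ satisfy the hypothesis of \eqref{ct2}. Only the field term needs comment. Sobolev's inequality on $B(x_j,r)$, applied to the $\mathfrak F$-valued function $y\mapsto a(g_y)\phi(X)$, bounds $\sigma_j^{-1}a(g_{x_j})\phi$ and $\sigma_j^{-1}a(r\nabla g_{x_j})\phi$ by $C\|\Theta_j\phi\|$. For the creation operators one uses $\|a^*(g_x)\phi\|^2\le\|a(g_x)\phi\|^2+C\eps\|\phi\|^2$.

\textbf{Step 3. Conclusion.}
Since $\chi_j\sigma_j\le C$, the Cauchy--Schwarz inequality and \eqref{ct2} give
\[
|(\bZ_j,\chi_jY_j)_j|\le C\|\bZ_j\|_j\,\|\Theta_j\psi\| .
\]
For the crowded particles we use the boundedness of the velocity, in the form \eqref{ct2}. By \eqref{r1},
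\[
\big|(\bZ_j,(1-\chi_j)Y_j)_j\big|=\Big|(f_j\Pi_j,\sigma_j^{-1}Y_j)_j-\tfrac12\la f_ju(x_j)\psi,\sigma_j^{-1}Y_j\psi\ra\Big|\le C\|\Theta_j\psi\|^2 .
\]
Summing over $j$ and using \eqref{sumtheta} completes the proof. \hfill$\square$

\section{Essential Self-Adjointness of the Hamiltonian. End of the Proofs}

In this section $N,r,\hbar$ are fixed, and constants may depend on them. The corresponding questions in the whole space are treated in \cite{HH}. On the torus they are simpler, because $|k|\ge2\pi$. Write $\mathcal K=d\Gamma(|k|)$ and $\mathbf A=\Phi(G_{x_j})$. In Steps 1 and 2, the letters $\Pi$, $T$, $\cR_s$ denote the undressed operators, with $T^2$ defined by its quadratic form.

\textbf{Step 1. Invariance of $\mathscr S$.}
Let $\Theta=(b+\mathcal K)^n(1+\tau(b+\mathcal K))^{-n}$ with $b\ge1$ and $\tau>0$. The relation $a_k\mathcal K=(\mathcal K+|k|)a_k$ and the rapid decay of $G$ give $\|[\mathbf A,\Theta]\Theta^{-1}\|\le C_nb^{-1/2}$, uniformly in $\tau$. For large $b$ the proof of \eqref{ct1} applies to this bounded weight in the sense of forms. Letting $\tau\to0$, we see that $(1+s)\cR_s$ and $\Pi\cR_s$ are bounded on $D(\mathcal K^n)$, uniformly in $s$.

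Differentiating $(T^2+s)\phi=\psi$ repeatedly in $X$, by means of difference quotients, shows that the operators $(1+s)\cR_s$ are equicontinuous on $\mathscr S$. Hence $T=\frac1\pi\int\cR_sT^2s^{-1/2}ds$ preserves $\mathscr S$. So do $W$, $W^*$ and $\mathbb G$, since $z$ is smooth in $(t,X)$ and rapidly decreasing in $k$. All the integrals in $s$ used above converge absolutely on $\mathscr S$. In particular, \eqref{r1} extends by truncation from bounded $X$ to operators which are continuous on $\mathscr S$.

\textbf{Step 2. Self-adjointness.}
Let $T_0$ and $\cR_s^0$ correspond to $\mathbf A=0$. On $\mathscr S$,
\[
T-T_0=\frac1\pi\int_0^\infty\cR_s(T^2-T_0^2)\cR^0_s\sqrt s\,ds,\qquad
T^2-T_0^2=-\Pi\cdot\mathbf A-\mathbf A\cdot p=|\mathbf A|^2-2\mathbf A\cdot p .
\]
Using the first expression for $s\le s_0$ and the second for $s>s_0$, we obtain
\[
\|(T-T_0)\psi\|\le C_{s_0}\|T_0^{1/4}(1+\mathcal K)^{1/2}\psi\|+Cs_0^{-1/2}\|(1+\mathcal K)\psi\| .
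\]
Thus $\mathscr H_N$ is a perturbation of $\mathscr H_0=\sum_j\sqrt{1+|p_j|^2}+\hbar\mathcal K$ with relative bound $0$. By the Kato--Rellich theorem it is self-adjoint on $D(\mathscr H_0)$, with core $\mathscr S$.

\textbf{Step 3. End of the proof of Theorem \ref{main}.}
By \eqref{split} and \eqref{weyl}, $NW\mathbb EW^*=\mathscr H_N-\mathbb G'(t)$. Here $\mathbb G'$ is the sum of $\sum_j\re(u(x_j)\cdot p_j)$, of $N\cN(\mathsf P)$, of a linear field operator and of a smooth function. It is a $C^1$ family of bounded operators from $D(\mathscr H_0)$ to $\mathfrak H_N$.

For a solution $\Psi(t)$ of the Schr\"odinger equation with data in $D(\mathscr H_N^2)$, conservation of energy gives
\[
N\dot\cE=-\la\Psi,\partial_t\mathbb G'\Psi\ra-\tfrac2\hbar\im\la\mathbb G'\Psi,\mathscr H_N\Psi\ra .
\]
This quadratic form is continuous on $D(\mathscr H_0)$, and on $\mathscr S$ it equals $N\la\delta\mathbb E\ra$. Therefore \eqref{final} extends to $D(\mathscr H_0)$ by density. The integrated estimates involve only quantities which are continuous on the form domain of $\mathscr H_0$. They extend to all wave functions of finite energy, and then to density operators by spectral decomposition. \hfill$\square$

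\medskip
\noindent\textit{Proof of Theorem \ref{classical}.}
The system \eqref{abraham} is semilinear, with a locally Lipschitz nonlinearity on the energy space, and it is globally well posed by conservation of energy. By continuity with respect to the data, we may assume that $a$ is rapidly decreasing.

The calculations of Sections 3 and 4 hold with Poisson brackets in place of commutators and with $(X,X')_j=X\cdot X'/(2T_j)$. The terms $O(\hbar)$ are absent. Proposition \ref{coulomb} and \eqref{bessel} are unchanged. Proposition \ref{force} follows directly from them, because $|\bZ_j|\le2T_j$ gives
\[
|(\bZ_j,Y_j)_j|\le\|\bZ_j\|_j^2+f_j^2+C\sigma_j^{-2}|Y_j|^2 .\tag*{$\square$}
\]

\section{Appendix A}

\noindent\textit{Proof of Lemma \ref{symbols}.}
(a) Expand $b=\sum_qb_q(t,x,k)e^{iq\cdot y}$. The kernel then has the symbol $\sum_qb_q(t,x,k+q)e^{iq\cdot x}$. The $b_q$ decrease rapidly in $q$, and a shift of $k$ by $q$ changes the weights in $S^m$ by at most a power of $\la q\ra$. By the mean value theorem, this symbol differs from $b(t,x,x,k)$ by an element of $S^{m-1}$.

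(b) Transposition and conjugation are covered by (a), and $r\nabla_x$ is absorbed by the weight $\la rk\ra^{-n}$. The kernel $\cD\mathsf b$ has the amplitude $\cD b+ik\cdot(u(x)-u(y))b$. The second term has order $m+1$ and vanishes for $x=y$, so (a) applies.

For a cloud with symbol $b$, the cloud $\cD g$ has the symbol $\cD b-i(u\cdot k)b$. The cloud $\mathsf Pg$ has the symbol $\sum_q\mathsf P(k,k-q)\,b(t,x,k-q)e^{iq\cdot x}$, which is $(u\cdot k)b$ modulo $S^m$ by the argument of (a). The terms of order $m+1$ cancel in $(\cD+i\mathsf P)g$.

(c) By Poisson summation and integration by parts, the dyadic piece $|k|\sim\lambda$ of the kernel is bounded by $C_n\lambda(1+\lambda r)^{-n}(1+\lambda|x-y|)^{-n}$. Sum over all dyadic $\lambda\ge1$, respectively over $\lambda\ge c/\ell$. \hfill$\square$

\medskip
\noindent\textit{Proof of Lemma \ref{cloud}.}
Write $F_x=\widehat\varphi(rk)\,d(t,x,k)e^{-ik\cdot x}$, and let $\vartheta=|k|-u\cdot k\ge c|k|$. Equation \eqref{cloudeq} becomes
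\[
(\vartheta-i\cD)d=(2|k|)^{-1/2}\mathbb P_ku .
\]
Let $d_0=(2|k|)^{-1/2}\mathbb P_ku/\vartheta$ and $d_{n+1}=i\cD d_n/\vartheta$. These are transverse classical symbols of order $-\frac32-n$, independent of $r$. A Borel sum of the $d_n$ solves the equation up to an error which decreases rapidly in $k$, together with all its derivatives.

We remove this error by solving the same equation along the characteristics of $u$, with zero initial value. Since $\vartheta$ is real, each derivative of the correction costs at most one power of $\la k\ra$. The correction is therefore also transverse and rapidly decreasing. \hfill$\square$

\medskip
\noindent\textit{Smooth solutions of \eqref{EM}.}
By \eqref{L} the function $L$ is convex. Hence $u\mapsto P=\gamma(u)u+\kappa\nabla L(u)$ is a diffeomorphism from the unit ball onto $\R^3$. Eliminating $\rho=1+\dv E$, we consider the system
\begin{gather*}
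\partial_tP+u\cdot\nabla P=E+u\times B,\qquad \partial_tB+u\dv B+\curl E=0,\\
\partial_tE+u\dv E-\curl B=-u+\textstyle\int(1+\dv E)u .
\end{gather*}
For frozen $u$, the principal part of the field equations conserves $\frac12(|E|^2+|B|^2)-u\cdot(E\times B)$ up to a divergence, by the identities for the Poynting vector and the Maxwell stress. This quadratic form is positive definite for $|u|<1$. The system is thus symmetrizable hyperbolic, with a nonlocal source term which is constant in $x$.

The standard energy method \cite{Majda} gives a unique local smooth solution for any smooth data with $\sup|u|<1$. Both $\dv B$ and $1+\dv E$ solve the continuity equation. Hence the conditions $\dv B=0$, $\rho\ge0$ and $\int E=\int B=0$ are propagated.

\end{document}
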